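# Simulated annealing in dimension-free time: a convergence analysis for spherical spin glasses via local stationarity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study simulated annealing and its Euler discretization for minimizing a mixed spherical spin glass $f$ with covariance $\xi$, that is, a Gaussian random polynomial on a sphere in $\mathbb R^N$. We prove that annealing reaches $\min f+\delta N$ for every $\delta>0$ in a time independent of $N$ if and only if $(\xi'')^{-1/2}$ is concave. This is also the exact condition under which some Lipschitz algorithm succeeds. Under this condition every sufficiently slow schedule works, the failure probability is exponentially small in $N$, and the law of the process tracks the Gibbs measure in relative entropy per coordinate through the glass transition. The proof uses no mixing estimate. It rests on a linear inequality between the energy deficit and the free energy deficit of locally stationary measures.

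*Key words:* Simulated annealing, dimension dependence, Euler discretization, full replica symmetry breaking, Langevin dynamics, stochastic localization, TAP equations.

## 1. Introduction

Simulated annealing (SA) looks for the global minimum of a function $f$ by a noisy gradient descent whose temperature $\tau_t$ is slowly lowered [KGV83, GH86]. In a fixed dimension it is well understood. The schedule $\tau_t\sim E/\ln t$ succeeds when $E$ exceeds the critical depth of $f$ [HKS89, Mic92]. Tang and Zhou [TZ21] used the Eyring–Kramers law to obtain polynomial tail bounds for the diffusion and its discretization; see [WZ26] for a recent higher-order variant. These arguments wait for the process to mix at each temperature. The estimates in [TZ21] suggest a running time exponential in the dimension, and the true dependence is left open there.

An exponential cost is to be expected in the worst case. However, SA was conceived with landscapes of spin glass type in mind, and one would like to know whether it is efficient on them. We answer this question for the standard continuous model. Fix $\gamma_2,\dots,\gamma_P\ge0$, not all zero, and let

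$$H(x)=\sum_{p=2}^P\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},\qquad \xi(q)=\sum_{p=2}^P\gamma_p^2q^p,$$

where the *disorder* $J$ has independent standard normal entries. We minimize $f=-H$ on $\mathbb S=\{x\in\mathbb R^N:|x|^2=N\}$. The minimum is of order $-N$, so an error $\delta N$ is a small relative error.

Let $\sigma$ be the uniform law on $\mathbb S$. The *continuous-time SA process* $(X_t;\,t\ge0)$ starts from $\sigma$ and has generator

$$\tau_t\Delta_{\mathbb S}-\nabla_{\mathbb S}f\cdot\nabla_{\mathbb S}.\tag{1}$$

The *discrete SA process* with step size $\eta$ starts from $x_0\sim\sigma$ and is defined by

$$x_{k+1}=\sqrt N\,\frac{w_k}{|w_k|},\qquad w_k=x_k-\eta\nabla f(x_k)+\sqrt{2\tau_{k\eta}\,\eta}\,Z_k,\tag{2}$$

where the $Z_k$ are independent standard normal vectors.

Let us recall what is known. Subag [Sub21] designed an algorithm that moves from the origin to the sphere along top eigenvectors of the Hessian. It attains $H/N\approx\mathsf{ALG}:=\int_0^1\sqrt{\xi''(q)}\,dq$, which is the maximum when $(\xi'')^{-1/2}$ is concave. Huang and Sellke [HS21, HS23] proved that no algorithm that is Lipschitz in $J$ exceeds $\mathsf{ALG}$.

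Less is known about thermal dynamics. Sellke [Sel24] showed that low-temperature Langevin dynamics attains $\mathsf{ALG}$ for the pure models $\xi(q)=q^p$. There $\mathsf{ALG}$ is not the optimum unless $p=2$, and for mixed models the bounds of [BGJ20, Sel24] do not match. Huang, Mohanty, Rajaraman and Wu [HMRW24] proved that SA samples from the Gibbs measure in part of the high-temperature phase. Physicists have long predicted that slow dynamics reaches the equilibrium energy under full replica symmetry breaking [CK94, CL07]. For general mixtures, simulations indicate that the final energy depends on the protocol [FFR21]; see also [LCLR26]. The comparison of SA with algorithmic thresholds is raised in [EM20].

**Main Results (Informal).**

1. *If $(\xi'')^{-1/2}$ is concave, then for each $\delta>0$ and each sufficiently slow schedule,*
$$\mathbb P(f(X_t)>\min f+\delta N)\le e^{-cN}\quad\text{for all }t\ge T,$$
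*for typical disorder. Neither the schedule nor $T$ depends on $N$.*
2. *Under the same condition, the scheme (2) reaches the same accuracy with a step size and a number of iterations independent of $N$.*
3. *If $(\xi'')^{-1/2}$ is not concave and $\delta$ is small, then no schedule succeeds in dimension-free time.*

The paper makes two contributions.

- **Global optimization through a glass transition.** To our knowledge, parts 1 and 2 give the first proof that SA efficiently finds near ground states of a mean-field spin glass with replica symmetry breaking. Part 3 is a short consequence of [HS23]. Together they show that plain SA finds the optimum whenever any Lipschitz algorithm can.
- **A substitute for the log-Sobolev inequality.** Let $D$ be the free energy deficit of the current law, and let $\beta=1/\tau$. Cooling increases $D$ at a rate equal to the energy deficit. For general laws one can only expect $dD/d\beta\le C\sqrt D$, which does not keep $D$ near zero. We prove that laws with small relative Fisher information satisfy the *linear* bound $dD/d\beta\le CD$, so Grönwall's lemma applies.

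We borrow several ideas. Small Fisher information is used in place of mixing in [BCESZ22, LMRRW24]. We use stochastic localization [Eld13], a version of the Thouless–Anderson–Palmer (TAP) iteration of [Bol14], Kac–Rice computations as in [Fyo04, AB13], and Subag's uniform concentration arguments [Sub21, Sub24]. The heuristic behind the linear bound is Monasson's relation between the number of metastable states and their free energy [Mon95].

Section 2 states the results, and Section 3 collects background. Section 4 proves the linear inequality. Continuous-time SA is treated in Section 5. Discrete SA and the converse are treated in Section 6. Section 7 concludes.

## 2. Main results

We use the following notation.

- We write $\langle u,v\rangle=u\cdot v/N$, $\|u\|^2=\langle u,u\rangle$ and $\operatorname{tr}=\operatorname{Tr}/N$. Thus $\mathbb E H(u)H(v)=N\xi(\langle u,v\rangle)$.
- The Gibbs measures are $\pi_{\beta,y}(dx)\propto e^{\beta H(x)+y\cdot x}\sigma(dx)$ and $\pi_\beta=\pi_{\beta,0}$.
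- $\mathrm{KL}$ denotes relative entropy, and $I(\nu|\pi)=4\int|\nabla_{\mathbb S}\sqrt{d\nu/d\pi}|^2d\pi$ is the Fisher information. We use $I$ only when the square root is smooth.
- The energy and entropy of a law $\nu$ on $\mathbb S$ are $e(\nu)=N^{-1}\int H\,d\nu$ and $s(\nu)=-N^{-1}\mathrm{KL}(\nu|\sigma)\le0$.

Constants $c,C>0$ may change from line to line, and never depend on $N$.

**Assumption 1.** *The function $\chi=(\xi'')^{-1/2}$ is concave on $(0,1]$.*

This forces $\xi''(0)>0$. An example is $\xi(q)=q^2+\gamma q^4$ with $0\le\gamma\le1/12$. Every non-quadratic model satisfying Assumption 1 has full replica symmetry breaking at zero temperature [CS17, Proposition 2].

Call a schedule *$a$-slow* if $\beta_t=1/\tau_t$ is $C^1$, with $0<\beta_0\le a$ and $0\le\dot\beta_t\le a$. Examples are $\beta_t=a(1+t)$ and $\tau_t=E/\ln(e+t)$ with $E\ge1/a$.

In the statements below, $\mathcal G_N$ is a set of disorders, depending only on $\xi$ and $N$, whose probability tends to one. It is defined in Section 3.1. Let $\mu_t$ be the law of $X_t$ given $J$.

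**Theorem 1.** *Let Assumption 1 hold.*

*(i) For all $b,\delta>0$ there exist $a>0$ and $N_0$ such that, for $N\ge N_0$, $J\in\mathcal G_N$ and every $a$-slow schedule,*
$$\mathrm{KL}(\mu_t|\pi_{\beta_t})\le\delta N\quad\text{whenever }\beta_t\le b.$$

*(ii) For each $\delta>0$ there exist $a,b,c>0$ and $N_0$ such that, for $N\ge N_0$, $J\in\mathcal G_N$ and every $a$-slow schedule,*
$$\mathbb P\big(f(X_t)>\min f+\delta N\mid J\big)\le e^{-cN}\quad\text{whenever }\beta_t\ge b.$$

**Theorem 2.** *In the setting of Theorem 1(ii), fix an $a$-slow schedule and $T$ with $\beta_T\ge b$. There exists $\eta_0>0$ such that, for each $\eta\in(0,\eta_0]$ and $k=\lceil T/\eta\rceil$,*
$$\mathbb P\big(f(x_k)>\min f+2\delta N\mid J\big)\le e^{-c'N}$$
*for some $c'>0$, all large $N$ and all $J\in\mathcal G_N$.*

**Theorem 3.** *If Assumption 1 fails, there exists $\delta>0$ with the following property. For every positive $C^1$ schedule and all $t,\eta,k$, none depending on $N$, both $\mathbb P(f(X_t)\le\min f+\delta N)$ and $\mathbb P(f(x_k)\le\min f+\delta N)$ tend to zero.*

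We now state the inequality behind Theorem 1. Under Assumption 1, let $q_*=q_*(\beta)$ be the smallest $q\in[0,1)$ with $\beta(1-q)\le\chi(q)$. Define

$$g_\beta(q)=\min\{\chi(q),\beta(1-q)\},\qquad \Xi(q)=\int_q^1(1-r)\xi''(r)\,dr,\qquad S(q)=\tfrac12\ln(1-q)-\tfrac12\beta^2\Xi(q),$$

$$e_\beta=\int_0^1g_\beta\,\xi''\,dq,\qquad F_\beta=\beta e_\beta+S(q_*),\qquad D_\beta(\nu)=F_\beta-\beta e(\nu)-s(\nu).$$

Here $e_\beta$ and $F_\beta$ are the equilibrium energy and free energy, and $D_\beta(\nu)$ is the *deficit* of $\nu$.

**Theorem 4.** *Let Assumption 1 hold. For each $b>0$ there exists $C_b$ with the following property. For each $\varepsilon>0$ there exist $\delta>0$ and $N_0$ such that, for $N\ge N_0$, $J\in\mathcal G_N$, $\beta\in[0,b]$ and every law $\nu$ on $\mathbb S$,*
$$I(\nu|\pi_\beta)\le\delta N\quad\Longrightarrow\quad e_\beta-e(\nu)\le C_b\,D_\beta(\nu)+\varepsilon.$$

The law $\nu$ may depend on $J$ arbitrarily. What matters is that $C_b$ does not depend on $\varepsilon$.

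## 3. Preliminaries

### 3.1. Typical disorder and uniform concentration

Let $\mathcal K_N$ be the set of $J$ whose component tensors all have injective norm at most $C\sqrt N$. It is convex. For large $C$ its probability tends to one, by a net argument. On $\mathcal K_N$,

$$|\nabla^kH(x)[v_1,\dots,v_k]|\le C_RN\|v_1\|\cdots\|v_k\|\qquad(k\ge0,\ \|x\|\le R).\tag{3}$$

In particular there exists $L$ with $|H(x)|\le LN$ and $\|\nabla H(x)\|\le L\|x\|$ for $\|x\|\le2$.

If $Y$ is an $\ell$-Lipschitz function of $J$ on $\mathcal K_N$, Gaussian isoperimetry gives

$$\mathbb P(\mathcal K_N\cap\{Y\le y_0\})\ge\tfrac12\ \Longrightarrow\ \mathbb P(\mathcal K_N\cap\{Y>y_0+\varepsilon\})\le e^{-\varepsilon^2/2\ell^2}.\tag{4}$$

Lemmas 2, 3 and 5 below assert that certain events hold *with high probability*, meaning with probability tending to one. In each case, the event for one value of the parameters covers nearby values after adjusting the tolerances by a factor of two. So countably many events suffice. We also include Lemma 3 for the Hamiltonians $H+\kappa\,x\cdot\nabla H$ with rational $\kappa\in[0,1]$. A diagonal argument gives sets $\mathcal G_N\subset\mathcal K_N$, of probability tending to one, that are contained in each of these events for all large $N$.

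Say that a random vector $X$ is *$\delta$-spread about $m$* if $\mathbb E\langle X-m,w\rangle^2\le\delta^2\|w\|^2$ for all $w$. The next lemma is a version of the uniform concentration idea of [Sub24].

**Lemma 1.** *Fix $m$ and the law of a pair $(X,p)$ with $\|X\|,\|p\|,\|m\|\le2$. Suppose that $X$ is $\delta$-spread about $m$, with $\delta\le1$. Then the following linear functionals of $J$ have norm at most $C\sqrt{\delta/N}$:*
$$N^{-1}\mathbb E[H(X)-H(m)],\qquad \mathbb E\langle p,\nabla H(X)-\nabla H(m)\rangle,\qquad\langle\nabla H(m),\mathbb EX-m\rangle.$$

*Proof.* The squared norm is the variance under the Gaussian law of $J$. For the third functional, use $\|\mathbb EX-m\|\le\delta$. For the other two, let $(X',p')$ be an independent copy. The variance is
$$N^{-1}\mathbb E[\Gamma(X,X')-\Gamma(X,m)-\Gamma(m,X')+\Gamma(m,m)],$$
where $\Gamma(u,u')$ equals $\xi(\langle u,u'\rangle)$, respectively $\xi'(\langle u,u'\rangle)\langle p,p'\rangle+\xi''(\langle u,u'\rangle)\langle p,u'\rangle\langle p',u\rangle$. The four terms differ only through inner products of $X-m$ or $X'-m$ with a bounded vector independent of it. These are $O(\delta)$ in $L^1$. ∎

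### 3.2. Hessians as a semicircular family

**Lemma 2.** *Fix $n,R,\varepsilon$. With high probability, for all $u_1,\dots,u_n$ with $\|u_i\|\le R$,*
$$\Big|\operatorname{tr}\big(\nabla^2H(u_1)\cdots\nabla^2H(u_n)\big)-\sum_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\xi''(\langle u_i,u_j\rangle)\Big|\le\varepsilon,$$
*where $\mathcal P$ ranges over the non-crossing pairings of $\{1,\dots,n\}$.*

*Proof.* Fix the points. On the orthogonal complement of their span, the Hessians are jointly Gaussian GOE matrices with covariances $\xi''(\langle u_i,u_j\rangle)/N$. Passing to this complement is a perturbation of bounded rank. So for fixed points the estimate follows from the asymptotic freeness of GOE matrices [AGZ10, Chapter 5], uniformly over bounded covariances.

Since $|\nabla^2H(u)|_{\rm HS}\le C|J|/\sqrt N$, the trace is $C/N$-Lipschitz on $\mathcal K_N$. By (4), the estimate fails on $\mathcal K_N$ with probability at most $e^{-cN^2}$. A union bound over a net of size $e^{CN}$, together with (3), completes the proof. ∎

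We use the Fock space form of the pairing sum. Associate to each $\nabla^2H(u)$ a vector in a real Hilbert space, with inner products $\xi''(\langle u,u'\rangle)$, and extend linearly. A linear combination $B$ of Hessians acts on the full Fock space by

$$B(A_1\otimes\cdots\otimes A_n)=B\otimes A_1\otimes\cdots\otimes A_n+(B,A_1)\,A_2\otimes\cdots\otimes A_n.\tag{5}$$

Lemma 2 says that $\operatorname{tr}$ is asymptotically the expectation in the vacuum $\Omega$. It also covers $\nabla^3H(u)[v]$. Indeed, by polynomial interpolation this matrix is a fixed linear combination of the Hessians at $u,u+v,\dots,u+Pv$.

### 3.3. The Parisi bound

Call $g:[0,1]\to(0,\infty)$ *admissible* if it is continuous, concave and nonincreasing, and put $G(q)=\frac12\int_0^q(g\xi''+1/g)$. Chen and Sen [CS17, Theorem 1] proved that, for every mixture $\xi$ and every $h\in\mathbb R$,

$$\max_{x\in\mathbb S}\Big\{\frac{H(x)}N+h\langle\mathbf 1,x\rangle\Big\}\longrightarrow\min_{g\text{ admissible}}\Big\{G(1)+\frac{h^2g(0)}2\Big\}\quad\text{in }L^1.\tag{6}$$

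By rotation invariance, $\mathbf 1$ may be replaced by an independent standard normal vector.

**Lemma 3.** *Fix an admissible $g$ and $\varepsilon>0$. There exists $\delta>0$ such that, with high probability, the following hold for all $\|m\|\le1$.*

*(a) $H(m)/N\le G(\|m\|^2)+\varepsilon$.*

*(b) Let $X$ satisfy $\|X\|\le1$ and be $\delta$-spread about $m$. Let $W$ be a standard normal vector, coupled arbitrarily with $X$. Then*
$$\frac{\mathbb EH(X)-H(m)}N\le\mathbb EG(\|X\|^2)-G(\|m\|^2)-\frac{(\mathbb E\langle W,X\rangle)^2}{2g(\|m\|^2)}+\varepsilon.$$

*Proof.* Fix $h$ and $m$, and put $q=\|m\|^2$. On $m^\perp$, the field $H_m(z)=H(m+z)-H(m)-\nabla H(m)\cdot z$ has mixture $s\mapsto\xi(q+s)-\xi(q)-\xi'(q)s$. Apply (6) on the sphere $\|z\|^2=r$, with the trial function $s\mapsto g(q+rs)/r$. Using finitely many radii and (3), we get

$$\max_{z\perp m,\ \|z\|^2\le1-q}\Big\{\frac{H_m(z)}N+h\langle W,z\rangle-G(q+\|z\|^2)+G(q)\Big\}\le\frac{h^2g(q)}2+o(1).\tag{7}$$

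Here $W$ is independent of $J$, and on $\mathcal K_N$ the error tends to zero in $L^1$. The case $m=0$, $h=0$ gives (a).

Let $Y$ be the supremum of
$$\mathbb E\big[N^{-1}(H(X)-H(m))+h\langle W,X\rangle-G(\|X\|^2)+G(q)\big]$$
over all couplings with $X$ being $2\delta$-spread about $m$. Projecting $X-m$ onto the disc in (7) moves it by $O(\sqrt\delta)$ in $L^2$. Hence $Y\le h^2g(q)/2+\varepsilon/4$ with high probability, if $\delta$ is small.

By Lemma 1 and (4), the event $Y>h^2g(q)/2+\varepsilon/2$ has probability at most $e^{-c\varepsilon^2N/\delta}$ on $\mathcal K_N$. Take a $\delta$-net of the unit ball with $(C/\delta)^N$ points whose norms lie in a fixed finite set, and a $\delta$-net of $|h|\le1/g(1)$. For small $\delta$ a union bound applies. Choosing $h$ close to $\mathbb E\langle W,X\rangle/g(q)$ gives (b). ∎

### 3.4. Equilibrium quantities

Let Assumption 1 hold and let $\beta\le b$. Then $1-q_*\ge c$. The function $\phi(q)=\chi(q)-\beta(1-q)$ is concave, with $\phi(1)=\chi(1)>0$. Therefore

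$$\phi(q)\le-\chi(1)(q_*-q)\ \text{ on }[0,q_*),\qquad\phi(q)\ge\chi(1)(q-q_*)\ \text{ on }[q_*,1].\tag{8}$$

Put
$$\psi(q)=\frac1{1-q}-\beta^2\xi'(q),\qquad\lambda(q)=\frac1{1-q}+\beta^2(1-q)\xi''(q).$$
The derivative $\psi'$ has the sign of $\phi$, so $\psi$ is minimal at $q_*$. By (8),

$$-2S'(q)=(1-q)\psi'(q)\ge c(q-q_*)\qquad(q\ge q_*).\tag{9}$$

Next, $F_\beta$ is the value at $q_*$ of $\beta\int_0^q\sqrt{\xi''}+\frac12\ln(1-q)+\frac12\beta^2\Xi(q)$. The $q$-derivative of this expression vanishes at $q_*$ when $q_*>0$. It follows that

$$\frac{dF_\beta}{d\beta}=e_\beta,\qquad F_0=0,\qquad\lim_{\beta\to\infty}\frac{F_\beta}\beta=\mathsf{ALG}.\tag{10}$$

Finally, $\chi\cdot(q\xi')''=(2q\sqrt{\xi''})'$. Integrating separately over $[0,q_*]$ and $[q_*,1]$ gives

$$1+\beta\int_0^1g_\beta\,(q\xi')''\,dq=\psi(q_*)+\beta^2\xi'(1).\tag{11}$$

## 4. Locally stationary measures

In this section we prove Theorem 4. Since
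$$\beta(e_\beta-e(\nu))=D_\beta(\nu)+s(\nu)-S(q_*),\tag{12}$$
the task is to bound the excess entropy by a multiple of the deficit. We do this in four steps. Except in Step 2, we fix a sequence $J\in\mathcal G_N$ along which $N\to\infty$, and all expectations are taken with $J$ fixed.

**Step 1: Constructing TAP centres.** We show that a sample from a locally stationary law comes with an approximate solution of the TAP equation.

**Lemma 4.** *Fix $\beta\ge0$. Let $\|y\|$ be bounded, let $I(\rho|\pi_{\beta,y})=o(N)$, and suppose that $1+\langle\beta\nabla H(x)+y,x\rangle$ converges in $\rho$-probability to a constant $\Lambda$. Then the equation $\psi(q)=\Lambda-\beta^2\xi'(1)$ has a solution in $[0,1)$. Let $q$ be the largest one.*

*For each $\delta>0$ there is a map $M=M(x)$, bounded uniformly in $N$, such that $x-M$ is $o(1)$-spread about $0$ and, with $\rho$-probability tending to one,*

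$$\begin{gathered}|\|M\|^2-q|\le\delta,\qquad|\langle x,M\rangle-q|\le\delta,\\ \|\beta\nabla H(M)+y-\lambda(q)M\|\le\delta,\qquad\Big|\frac{H(x)-H(M)}N-\beta\Xi(q)\Big|\le\delta.\end{gathered}\tag{13}$$

*Proof.* Write $\approx$ when a difference tends to zero in $\rho$-probability, and put $\zeta=\beta^2\xi$. Call a vector field $V$ *regular* if it and each of its derivatives are bounded on $\mathbb S$ in the norm $\|\cdot\|$, uniformly in $N$. By (3), all fields below are regular.

*A Stein identity.* The tangential part of $V$ has divergence $\operatorname{Tr}\nabla V-N\langle x,V\rangle+O(1)$. Integration by parts and $I(\rho|\pi_{\beta,y})=o(N)$ show that
$$\varphi=\langle\Lambda x-\beta\nabla H(x)-y,V\rangle-\operatorname{tr}\nabla V$$
has $\rho$-mean $o(1)$. The field $\varphi V$ is also regular, and $\operatorname{tr}\nabla(\varphi V)=\varphi\operatorname{tr}\nabla V+O(1/N)$. Applying the same statement to it gives $\int\varphi^2d\rho\to0$. Thus

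$$\langle\Lambda x-\beta\nabla H(x)-y,V\rangle\approx\operatorname{tr}\nabla V.\tag{14}$$

Let $\mathcal S_n$ be the linear space of regular fields $Z$ for which there is a kernel $\mathsf K$ with $\langle Z,V\rangle\approx\operatorname{tr}(\mathsf K\nabla V)$ for every regular $V$. The kernel is required to be a fixed noncommutative polynomial, of degree at most $n$, in Hessians evaluated at regular fields. The integrals in $\theta$ below have polynomial integrands, so they are finite linear combinations.

*The iteration.* Put $M_0=x$, $q_0=1$ and $c_0=0$. Terms with a factor $c_0$ are omitted. Define
$$U_{k+1}=\beta\nabla H(M_k)+y-c_k\zeta''(q_k)M_{k-1},\qquad p_{k+1}=\Lambda-\zeta'(1)+\zeta'(q_k),$$
and $Z_{k+1}=p_{k+1}x-U_{k+1}$. Once we know that $p_{k+1}\ge1$, set
$$c_{k+1}=1/p_{k+1},\qquad q_{k+1}=1-c_{k+1},\qquad M_{k+1}=c_{k+1}U_{k+1}.$$
Let $A_k=\beta\nabla^2H(M_k)$. We prove by induction on $k\ge1$ that

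$$Z_k\in\mathcal S_{k-1},\qquad\langle Z_k,x\rangle\approx1,\qquad(\nabla U_k)\Omega\approx c_1\cdots c_{k-1}\,A_{k-1}\otimes\cdots\otimes A_0.\tag{15}$$

For $k=1$ this follows from (14). Assume that (15) holds up to $k$.

Tensors of different degrees are orthogonal, so every field in $\mathcal S_{k-1}$ is asymptotically orthogonal to $U_k$. In particular $p_k\approx\|Z_k\|^2\ge\langle Z_k,x\rangle^2\approx1$, and $M_k$ is well defined. Since $x-M_i=c_iZ_i$, we also get

$$\langle M_i,M_j\rangle\approx q_j\qquad(0\le i\le j\le k).\tag{16}$$

Now $\nabla U_{k+1}=A_k\nabla M_k-c_k\zeta''(q_k)\nabla M_{k-1}$. By (16), the second term cancels the contraction in (5). This proves the third assertion of (15) for $k+1$.

For the other two assertions we use a further consequence of (5). If $B$ is a linear combination of Hessians and $\deg\mathsf K\le j\le k$, then

$$\operatorname{tr}(\mathsf KB\,\nabla M_j)\approx c_j\operatorname{tr}(BA_{j-1})\operatorname{tr}(\mathsf K\nabla M_{j-1}).\tag{17}$$

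Let $d=M_{k-1}-M_k\in\mathcal S_{k-1}$, with kernel $\mathsf K$. Put $\ell=q_{k-1}-q_k$, $Y_\theta=M_k+\theta d$ and $r_\theta=q_k+\theta\ell$. By (16), $\|d\|^2\approx\ell$. Also by (16), for $j\le k-1$ we have $\operatorname{tr}(\mathsf K\nabla M_j)\approx\langle d,M_j\rangle\approx\ell$ and $\langle Y_\theta,M_j\rangle\approx r_\theta$. So (17) gives

$$\operatorname{tr}(\mathsf KB\,\nabla Y_\theta)\approx\ell\big[\theta c_{k-1}\operatorname{tr}(BA_{k-2})+(1-\theta)c_k\operatorname{tr}(BA_{k-1})\big].\tag{18}$$

Note that $\theta c_{k-1}+(1-\theta)c_k=1-r_\theta$. With $\bar A=\beta\int_0^1\nabla^2H(Y_\theta)\,d\theta$, we have
$$\beta\langle\nabla H(M_{k-1})-\nabla H(M_k),V\rangle=\langle d,\bar AV\rangle\approx\operatorname{tr}(\mathsf K\bar A\nabla V)+\beta\int_0^1\operatorname{tr}\big(\mathsf K\,\nabla^3H(Y_\theta)[V]\,\nabla Y_\theta\big)d\theta.$$
By Lemma 2, $\beta\operatorname{tr}(\nabla^3H(Y_\theta)[V]A_j)\approx\zeta'''(r_\theta)\langle V,M_j\rangle$ for $j\le k-1$. Inserting this in (18) yields

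$$\langle U_k-U_{k+1},V\rangle\approx\operatorname{tr}(\mathsf K\bar A\nabla V)+\langle\alpha_1M_{k-1}+\alpha_2M_{k-2},V\rangle.\tag{19}$$

Here $\alpha_1,\alpha_2$ are constants, $\alpha_2=0$ if $k=1$, and
$$\alpha_1+\alpha_2=\int_{q_k}^{q_{k-1}}(1-r)\zeta'''(r)\,dr-\big[(1-r)\zeta''(r)\big]_{q_k}^{q_{k-1}}=p_k-p_{k+1}.$$
Since $x-M_j\in\mathcal S_{k-1}$ for $j\le k$, (19) shows that $Z_{k+1}-Z_k\in\mathcal S_k$.

Next take $V=M_k$ in (19). By (17), the trace is asymptotic to $c_k\ell\int_0^1\zeta''(r_\theta)d\theta=c_k(p_k-p_{k+1})$. By (16), the last term is asymptotic to $q_k(p_k-p_{k+1})$. Moreover $x-M_k$ is asymptotically orthogonal to $U_k$ and $U_{k+1}$. Hence $\langle U_k-U_{k+1},x\rangle\approx p_k-p_{k+1}$, that is, $\langle Z_{k+1},x\rangle\approx1$. This completes the induction.

*Passing to the limit.* Since $\ell\ge0$, the sequence $q_k$ is nonincreasing. It is the orbit of $1$ under an increasing map, so it converges to the largest fixed point $q$ of that map. The fixed points are the solutions of $\psi(q)=\Lambda-\zeta'(1)$.

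Take $M=M_k$ with $k$ large. The first three bounds in (13) follow from (16) and the identity $p_{k+1}M_{k+1}=U_{k+1}$. For the fourth, (18) with $B=\nabla^2H(Y_\theta)$ gives
$$\frac{H(M_{k-1})-H(M_k)}N=\int_0^1\langle d,\nabla H(Y_\theta)\rangle\,d\theta\approx\beta\int_{q_k}^{q_{k-1}}(1-r)\xi''(r)\,dr,$$
and we sum over $k$. Finally, $x-M\in\mathcal S_{k-1}$ gives $\langle x-M,w\rangle\approx0$ for every bounded sequence of constant vectors $w$. This is the spread property. ∎

**Step 2: Bounding the entropy by counting TAP centres.** A single TAP centre accounts for entropy $S(q)$. We show that a spread family of centres with variance $v$ adds only $O(v^3)$.

**Lemma 5.** *There exists $C_0=C_0(\xi)$ with the following property. Fix $\beta>0$, $q\in[q_*,1)$, $v\in[0,q]$ and $\varepsilon>0$. There exists $\delta>0$ such that, with high probability,*
$$s(\rho)\le S(q)+C_0v^3+\varepsilon$$
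*for every law $\rho$ that admits a map $M$ and vectors $m,y$ satisfying the following:*

- *$\|m\|\le1$ and $|\|m\|^2-(q-v)|\le\delta$;*
- *under $\rho$, both $x$ and $M(x)$ are $\delta$-spread about $m$;*
- *(13) holds with $\rho$-probability at least $1-\delta$.*

*Proof.* Suppose first that $v>0$, and write $\lambda=\lambda(q)$. We choose small parameters in the order $\alpha$, then $\kappa$, then $\delta$. We write $\mathrm{err}$ for a quantity that can be made arbitrarily small by these choices, for large $N$.

*A first moment.* Fix deterministic $m',y'$ with $\|m'\|\le1$, $\|m'\|^2=q-v+O(\delta)$ and $\|y'\|\le C$. Define
$$R(z)=\beta(\nabla H(z)-\nabla H(m'))-\lambda(z-m')+y',$$
$$K(x,z)=\beta\big(H(x)-H(z)-\nabla H(z)\cdot(x-z)\big),\qquad\Phi(x,z)=K(x,z)-\frac{|R(z)|^2}{2\kappa^2}.$$
Let $\mathcal A\subset\mathbb S\times\mathbb R^N$ be the set of $(x,z)$ for which each of
$$\|z\|^2-q,\quad\langle x,z\rangle-q,\quad\langle z-m',m'\rangle,\quad\langle x-m',m'\rangle,\quad\langle z-m',y'\rangle$$
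is at most $\sqrt\kappa$ in absolute value. On $\mathcal A$, the point $z$ lies in a ball about $m'$, and $x$ lies in a cap determined by $z$. Hence
$$N^{-1}\ln(\sigma\otimes\mathrm{Leb})(\mathcal A)\le\tfrac12\ln(2\pi ev)+\tfrac12\ln(1-q)+\mathrm{err}.$$

Put $\omega=\beta^2(\xi'(q)-\xi'(q-v))$. Differentiating the covariance of $H$ gives the following on $\mathcal A$, up to errors $O(\sqrt\kappa)$:

- $N^{-1}\operatorname{Var}K=\beta^2\Xi(q)$ and $\|\operatorname{Cov}(R,K)\|=0$;
- the covariance matrix $\Sigma$ of $R$ is $\omega\,\mathrm{Id}$ plus a matrix of rank at most two;
- the variance of $R$ in the unit direction of $z-m'$ is $\omega+\beta^2\xi''(q)v$.

With $\bar R=\mathbb ER+\operatorname{Cov}(R,K)$, a Gaussian integral gives
$$\mathbb Ee^\Phi=e^{\operatorname{Var}K/2}\det(\mathrm{Id}+\Sigma/\kappa^2)^{-1/2}\exp\big(-\tfrac12\bar R^T(\Sigma+\kappa^2)^{-1}\bar R\big).$$
We bound the quadratic form from below by Cauchy–Schwarz in the direction $z-m'$. This gives $N^{-1}\ln\mathbb E\int_{\mathcal A}e^\Phi\le y_0+\mathrm{err}$, where

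$$y_0=\tfrac12\ln(1-q)+\tfrac12\beta^2\Xi(q)+\tfrac12\ln\frac{2\pi e\,v\kappa^2}{\omega}-\frac{\lambda^2v}{2(\omega+\beta^2\xi''(q)v)}.$$

*Uniformity in $m'$ and $y'$.* Let $Y$ be the supremum of $N^{-1}(\mathrm{Ent}(\mathsf P)+\int\Phi\,d\mathsf P)$ over all laws $\mathsf P$ on $\mathcal A$ under which $x$ and $z$ are $C\delta$-spread about $m'$. Here $\mathrm{Ent}$ is the differential entropy with respect to $\sigma\otimes\mathrm{Leb}$.

The Gibbs variational principle and Markov's inequality give $Y\le y_0+\mathrm{err}$ with high probability. On $\mathcal K_N$, the derivative of $N^{-1}\int\Phi\,d\mathsf P$ in $J$ is a sum of functionals covered by Lemma 1, with $p$ proportional to $x-z+R(z)/\kappa^2$. Since $\mathcal K_N$ is convex, $Y$ is $C_\kappa\sqrt{\delta/N}$-Lipschitz there. By (4), the bound $Y\le y_0+\mathrm{err}$ then holds with high probability simultaneously over $\delta$-nets of $m'$ and $y'$, which contain $(C/\delta)^{2N}$ pairs. We work on this event.

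*A test law.* Let $\rho,M,m,y$ be as in the statement. By (13), $\|y\|\le C$. Choose net points $m'$ near $m$ and $y'$ near $y+\beta\nabla H(m')-\lambda m'$.

Condition $\rho$ on (13) and on the event that the inner products of $x-m'$ and $M-m'$ with $m',y,y'$ are at most $\sqrt\delta$ in absolute value. These events have joint probability $1-O(\delta)$. Call the conditioned law $\rho'$. Let $\mathsf P$ be the law of $(x,z)$, where $x\sim\rho'$ and
$$z=M+\kappa\big((\lambda-\beta\nabla^2H(M))^2+\alpha^2\big)^{-1/2}U,$$
with $U$ independent and uniform in $\{\|u\|\le1\}$. This law is allowed in the definition of $Y$.

By Taylor's formula, $\|R(z)\|\le2\delta+\kappa+C\kappa^2/\alpha^2$. Also $\beta\langle\nabla H(M),x-M\rangle=\langle\lambda M-y,x-M\rangle+O(\delta)=O(\sqrt\delta)$. Together with (13), these give
$$N^{-1}\int\Phi\,d\mathsf P\ge\beta^2\Xi(q)-\tfrac12-\mathrm{err}.$$

Since $q\ge q_*$, we can write $\beta(1-q)\sqrt{\xi''(q)}=e^{-r_1}$ with $r_1\ge0$. Then $\lambda=2\beta\sqrt{\xi''(q)}\cosh r_1$. The integral of $\ln(\lambda-\cdot)$ against the semicircle law of variance $\beta^2\xi''(q)$ is
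$$\mathcal L=\ln\big(\beta\sqrt{\xi''(q)}\big)+r_1+\tfrac12e^{-2r_1}.$$
By Lemma 2,
$$N^{-1}\mathrm{Ent}(\mathsf P)\ge s(\rho')+\tfrac12\ln(2\pi e\kappa^2)-\mathcal L-\mathrm{err}.$$

Define $r_2\ge0$ by $e^{2r_2}=\beta^2\xi''(q)v/\omega$. Comparing the two lower bounds with $Y\le y_0+\mathrm{err}$ gives
$$s(\rho')\le S(q)+\big(r_1-\tfrac12\sinh2r_1\big)+\big(r_2-\cosh^2r_1\tanh r_2\big)+\mathrm{err}\le S(q)+\tfrac13r_2^3+\mathrm{err}.$$
Since $e^{2r_2}\le\xi''(q)/\xi''(q-v)$ and $\xi''(0)>0$, we have $r_2\le C(\xi)v$. Finally, $s\le0$ implies $s(\rho)\le(1-C\delta)s(\rho')+N^{-1}\ln2$. This proves the lemma for $v>0$.

If $v=0$, then $\|M-m'\|$ is small under $\rho'$. Repeat the argument without the variable $z$, taking $\Phi=K(x,m')$ and $\mathcal A=\{x:|\langle x,m'\rangle-q|\le\sqrt\kappa\}$. This gives $s(\rho')+\beta^2\Xi(q)\le\frac12\ln(1-q)+\frac12\beta^2\Xi(q)+\mathrm{err}$, as required. ∎

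**Step 3: Bounding the deficit by stochastic localization.** In Steps 3 and 4, $t$ is an auxiliary time, unrelated to annealing. Let $x\sim\nu$ and $y_t=tx+B_t$, where $B$ is an independent Brownian motion in $\mathbb R^N$. Given the observations up to time $t$, the law of $x$ is proportional to $e^{y_t\cdot x}\nu(dx)$.

Let $\Gamma_t$ be its covariance matrix. Its mean is a martingale with diffusion matrix $\Gamma_t$, so $\int_0^\infty\mathbb E\operatorname{Tr}\Gamma_t^2\,dt\le N$. Given $\Delta\in(0,1)$, we can therefore choose $t_0\in[0,\Delta]$ such that the times $t_j=t_0+j\Delta$ satisfy $\sum_j\mathbb E\operatorname{Tr}\Gamma_{t_j}^2\le N/\Delta$.

Write $\nu_j$, $m_j$ and $\mathbb E_j$ for the conditional law, mean and expectation at time $t_j$, and put $Q_j=\|m_j\|^2$. For each fixed $j$, the law $\nu_j$ is $o(1)$-spread about $m_j$ with probability tending to one. We need four standard facts:

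$$\mathbb E(1-Q_j)\le1/t_j,\tag{20}$$
$$s(\nu_j)\le\tfrac12\ln(1-Q_j+C/N),\tag{21}$$
$$s(\nu)\le\mathbb E\Big[s(\nu_n)+\frac\Delta2\sum_{j<n}(1-Q_j)\Big]+\frac\Delta2\quad\text{for each bounded stopping index }n,\tag{22}$$
$$\mathbb E_j\langle W_j,m_{j+1}\rangle=\sqrt\Delta\,\mathbb E_j(1-Q_{j+1}),\qquad W_j=(B_{t_{j+1}}-B_{t_j})/\sqrt\Delta.\tag{23}$$

For (20), compare $m_j$ with the estimator $y_{t_j}/t_j$. For (21), multiply $x$ by the norm $\|Z\|$ of an independent standard normal vector, and use that Gaussians maximize entropy at a given variance. For (22), note that $N(s(\nu_j)-\mathbb E_js(\nu_{j+1}))$ is the mutual information of a Gaussian channel, so it is at most $\frac\Delta2\operatorname{Tr}\Gamma_{t_j}$. Finally, (23) is Gaussian integration by parts.

**Lemma 6.** *Let $0<\beta\le b$ and suppose that $D_\beta(\nu)\to D<\infty$. Then $D\ge0$, and for every $T$,*

$$\limsup_{\Delta\to0}\limsup_{N\to\infty}\ \Delta\sum_{j<T/\Delta}\mathbb E(q_*-Q_j)_+\le CD.\tag{24}$$

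*If $D\le1$, then also*

$$\limsup_{N\to\infty}\Big(1+\beta\int\langle x,\nabla H(x)\rangle\,d\nu\Big)\le\psi(q_*)+\beta^2\xi'(1)+C\sqrt D.\tag{25}$$

*The constant $C$ depends only on $\xi$ and $b$.*

*Proof.* Take the admissible function $g=g_\beta+\beta\varepsilon$ with $\varepsilon\in(0,1)$, and let $n=\lceil T/\Delta\rceil$. Apply Lemma 3(a) to $m_0$, and apply Lemma 3(b) conditionally to each pair $(m_{j+1},W_j)$. The vector $m_{j+1}$ is spread about $m_j$, because its conditional covariance is at most $\Gamma_{t_j}$. Since $Q_j$ is a submartingale,
$$(\mathbb E_j(1-Q_{j+1}))^2\ge(1-Q_j)^2-2\,\mathbb E_j(Q_{j+1}-Q_j).$$
Using (23) and summing over $j$, we obtain
$$\frac{\mathbb EH(m_n)}N\le\mathbb EG(Q_n)-\frac\Delta2\sum_{j<n}\mathbb E\frac{(1-Q_j)^2}{g(Q_j)}+\frac\Delta{\beta\varepsilon}+o(1).$$
By Taylor's formula and (20), the left side is within $C/T$ of $e(\nu)$. Combining with (21) and (22),
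$$\begin{aligned}\beta e(\nu)+s(\nu)\le{}&\mathbb E\big[\beta G(Q_n)+\tfrac12\ln(1-Q_n+\varepsilon)\big]\\&+\frac\Delta2\sum_{j<n}\mathbb E\Big[1-Q_j-\frac{\beta(1-Q_j)^2}{g(Q_j)}\Big]+\frac CT+\frac{C\Delta}\varepsilon+o(1).\end{aligned}$$

Direct integration shows that the first bracket is at most $F_\beta+C\varepsilon$ when $Q_n\ge q_*$. It is at most $C$ when $Q_n<q_*$, which by (20) has probability at most $C/T$. By (8), the second bracket is at most $C\varepsilon-c(q_*-Q_j)_+$. Hence
$$c\,\Delta\sum_{j<n}\mathbb E(q_*-Q_j)_+\le D+C\Big(\frac1T+\varepsilon(T+1)+\frac\Delta\varepsilon\Big)+o(1).$$
Let $N\to\infty$, $\Delta\to0$, $\varepsilon\to0$ and $T\to\infty$, in this order. The left side is nondecreasing in $T$, so we obtain $D\ge0$ and (24).

Now repeat the argument with the same $g$ for the Hamiltonian $H+\kappa\,x\cdot\nabla H$. Its mixture is $\xi_\kappa(q)=\sum_p(1+\kappa p)^2\gamma_p^2q^p$. The function $G$ increases by at most $\frac12\int_0^1g\,(\xi_\kappa''-\xi'')$. Thus
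$$\kappa\beta\limsup_N\int\langle x,\nabla H\rangle\,d\nu\le D+\kappa\beta\int_0^1g_\beta\,(q\xi')''\,dq+C\kappa^2.$$
Optimizing over rational $\kappa\in(0,1]$ and using (11) gives (25). ∎

**Step 4: Proof of Theorem 4.** We argue by contradiction, with $C_b$ to be fixed below. If the theorem fails, there are $\varepsilon>0$, $\beta\in[0,b]$ and a sequence with $I(\nu|\pi_\beta)=o(N)$ and
$$\Psi(\nu):=e_\beta-e(\nu)-C_bD_\beta(\nu)\ge\varepsilon.$$
Here we have used (3) to replace a convergent sequence $\beta_N$ by its limit.

*Fixing the radial derivative.* Put $\Lambda(x)=1+\beta\langle x,\nabla H(x)\rangle$. Take a smooth partition of unity $\sum_i\varphi_i^2=1$ on $\mathbb R$ at scale $N^{-1/4}$, and write $\varphi_i(\Lambda(x))^2\nu(dx)=w_i\,\nu^i(dx)$ with probability measures $\nu^i$. There are $O(N^{1/4})$ nonzero terms, and $|\nabla\Lambda|=O(N^{-1/2})$. Therefore
$$\sum_iw_iI(\nu^i|\pi_\beta)\le I(\nu|\pi_\beta)+o(1),\qquad\Psi(\nu)\le\sum_iw_i\Psi(\nu^i)+o(1).$$
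Since $\Psi$ is bounded above, the indices with $\Psi(\nu^i)\ge\varepsilon/2$ have total weight bounded away from zero. One of them has Fisher information $o(N)$, and we replace $\nu$ by that law.

Along a subsequence, $\Lambda(x)$ now converges in $\nu$-probability to a constant $\Lambda$, and $e(\nu),s(\nu),D_\beta(\nu)$ converge to finite limits $e,s,D$. We have $D\ge0$ by Lemma 6, or trivially if $\beta=0$. It suffices to prove that $e_\beta-e\le CD$ with $C=C(\xi,b)$, and then to take $C_b=C$.

*High temperature.* Suppose that $\beta L<1$, and apply Lemma 4 with $y=0$. Since $\lambda(q)\ge1$ and $\|\nabla H(M)\|\le L\|M\|$, (13) forces $q=0$. It then gives $e=\beta\Xi(0)\ge e_\beta$.

*The remaining temperatures.* Let $1/L\le\beta\le b$. As $e_\beta-e$ is bounded, we may assume that $D$ is below a small constant depending on $\xi$ and $b$.

Lemma 4 shows that $\Lambda-\beta^2\xi'(1)\ge\psi(q_*)$. So for $t\ge0$ there is a unique $q(t)\in[q_*,1)$ with
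$$\psi(q(t))=\Lambda+t-\beta^2\xi'(1).$$
Put $u(t)=q(t)-q_*$ and $u_0=u(0)$. By (9) and (25),

$$\frac d{dt}S(q(t))=-\frac{1-q(t)}2,\qquad\frac d{dt}u^3\le Cu,\qquad S(q(0))\le S(q_*)-cu_0^2,\qquad u_0^2\le C\sqrt D.\tag{26}$$

Fix $\Delta$ and $T$, and pass to a subsequence along which $t_0$ converges. The density $d\nu_j/d\pi_{\beta,y_{t_j}}$ is proportional to $d\nu/d\pi_\beta$. Hence
$$\mathbb E\,I(\nu_j|\pi_{\beta,y_{t_j}})=I(\nu|\pi_\beta)=o(N).$$
Also $\langle y_{t_j},x\rangle-t_j\to0$ in probability. So, outside a set of observations of vanishing probability, $\nu_j$ satisfies the hypotheses of Lemma 4 with $\Lambda+t_j$ in place of $\Lambda$.

For such observations, both $x$ and $M$ are $o(1)$-spread about $m_j$. In particular $Q_j\le q(t_j)+o(1)$. Apply Lemma 5 along any subsequence of such observations on which $Q_j$ converges. This gives

$$s(\nu_j)\le S(q(t_j))+C_0(v_j)_+^3+o(1),\qquad v_j:=q(t_j)-Q_j=u(t_j)+q_*-Q_j,\tag{27}$$

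in probability. Since $s\le0$, the positive part of the error also tends to zero in $L^1$.

Let $n$ be the first $j$ with $q_*-Q_j\le u(t_j)$, capped at $\lceil T/\Delta\rceil$. Insert (27) in (22), and compare a monotone Riemann sum with the first identity in (26). We get
$$s\le S(q(0))+\mathbb E\Big[\frac\Delta2\sum_{j<n}v_j+C_0(v_n)_+^3\Big]+\Delta+o(1).$$

For $j<n$ we have $u(t_j)\le(q_*-Q_j)_+$, and so $v_j\le2(q_*-Q_j)_+$. By (20), the stopping condition holds at $n$ except with probability $C/T$. When it holds, $v_n\le2u(t_n)$, and (26) gives
$$u(t_n)^3\le u_0^3+C\Delta+C\Delta\sum_{j<n}(q_*-Q_j)_+.$$
Consequently,
$$s\le S(q_*)-cu_0^2+Cu_0^3+C\Delta\sum_{j<T/\Delta}\mathbb E(q_*-Q_j)_++C\Delta+\frac CT+o(1).$$
Since $D$ is small, the last bound in (26) gives $Cu_0^3\le cu_0^2$. Let $N\to\infty$, $\Delta\to0$ and $T\to\infty$. By (24), $s\le S(q_*)+CD$. Now (12) and $\beta\ge1/L$ give $e_\beta-e\le CD$. ∎

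## 5. Continuous-time simulated annealing

We prove Theorem 1 in three steps. Fix $J\in\mathcal G_N$ with $N$ large.

**Step 1: A differential inequality for the free energy.** To obtain an exponential tail bound, we tilt the process. Fix a terminal time $T$ and $\theta\ge0$. For $t\le T$, let
$$h_t(x)=\mathbb E[e^{-\theta H(X_T)}\mid X_t=x],\qquad\nu_t\propto h_t\,\mu_t,\qquad R_t=\frac{\tau_t}N\int|\nabla_{\mathbb S}\ln h_t|^2d\nu_t.$$
If $\theta=0$, then $\nu_t=\mu_t$. In general, the laws $\nu_t$ have smooth positive densities, and they are the marginals of the diffusion (1) with the additional drift $2\tau_t\nabla_{\mathbb S}\ln h_t$.

The backward equation for $h_t$ gives $NR_t=\frac d{dt}\int\ln h_t\,d\nu_t$. Since $|\ln h_t|\le\theta LN$,
$$\int_0^TR_t\,dt\le2\theta L,\qquad s(\nu_0)\ge-2\theta L.$$

Put $\Phi_t=\beta_te(\nu_t)+s(\nu_t)$ and $I_t=I(\nu_t|\pi_{\beta_t})/N$. The Fokker–Planck equation and Young's inequality give

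$$\begin{aligned}\dot\Phi_t&=\dot\beta_te(\nu_t)+\tau_tI_t-\frac{2\tau_t}N\int\nabla_{\mathbb S}\ln\frac{d\nu_t}{d\pi_{\beta_t}}\cdot\nabla_{\mathbb S}\ln h_t\,d\nu_t\\&\ge\dot\beta_te(\nu_t)+\tfrac12\tau_tI_t-2R_t.\end{aligned}\tag{28}$$

**Step 2: Tracking equilibrium.** Fix $b$ and $\varepsilon$. The quantity $e_\beta-e(\nu)-C_bD_\beta(\nu)$ is bounded above. So Theorem 4 provides $C_\varepsilon$ such that, for all $\beta\le b$ and all $\nu$,
$$e_\beta-e(\nu)\le C_bD_\beta(\nu)+\varepsilon+C_\varepsilon I(\nu|\pi_\beta)/N.$$
Let $D_t=F_{\beta_t}-\Phi_t$. By (10) and (28), as long as $\beta_t\le b$,
$$\dot D_t\le\dot\beta_t(C_bD_t+\varepsilon)+\Big(aC_\varepsilon-\frac1{2b}\Big)I_t+2R_t.$$
If $a\le1/(2bC_\varepsilon)$, the middle term is nonpositive. Also $D_0\le Ca+2\theta L$. Grönwall's lemma yields

$$D_t\le e^{bC_b}(Ca+b\varepsilon+6\theta L)\quad\text{whenever }\beta_t\le b.\tag{29}$$

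The right side can be made arbitrarily small by choosing $\varepsilon$ and $\theta$ first, and then $a$.

Take $\theta=0$. We have $N^{-1}\mathrm{KL}(\mu_t|\pi_{\beta_t})=D_t-D_{\beta_t}(\pi_{\beta_t})$. Lemma 6, applied along subsequences, shows that $D_\beta(\pi_\beta)\ge-o(1)$ uniformly in $\beta\le b$ and $J\in\mathcal G_N$. This proves (i).

**Step 3: Late times and the tail probability.** By (10), we can choose $b\ge1$ with $F_b/b\ge\mathsf{ALG}-\delta/8$. Choose $\varepsilon,\theta>0$ and $a<b$ so that $4\theta L$ and the right side of (29) are both at most $\delta/8$.

Suppose that $\beta_T\ge b$, and let $t_1\le T$ satisfy $\beta_{t_1}=b$. Since $\dot\tau_t\le0$ and $s\le0$, (28) gives
$$\frac d{dt}(\tau_t\Phi_t)\ge\dot\tau_t\,s(\nu_t)-2\tau_tR_t\ge-2R_t\qquad(t\ge t_1).$$
Hence
$$e(\nu_T)\ge\tau_T\Phi_T\ge\frac{F_b-D_{t_1}}b-4\theta L\ge\mathsf{ALG}-\frac{3\delta}8.$$
Lemma 3(a) with $g=\chi$ gives $\max H\le N(\mathsf{ALG}+\delta/8)$. Thus $Ne(\nu_T)\ge\max H-\delta N/2$.

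By convexity in $\theta$, $\ln\mathbb Ee^{-\theta H(X_T)}\le-\theta Ne(\nu_T)$. Markov's inequality now gives
$$\mathbb P\big(H(X_T)<\max H-\delta N\mid J\big)\le e^{-\theta\delta N/2}.$$
None of the constants depends on $T$, so (ii) follows. ∎

## 6. Discrete simulated annealing

We first compare the two processes. This comparison does not use Assumption 1.

**Lemma 7.** *Fix a positive $C^1$ schedule and $T>0$. There exists $C_T$ such that, for each small $\eta$, the processes can be coupled so that*
$$\mathbb P\Big(\max_{k\eta\le T}\|x_k-X_{k\eta}\|>C_T\sqrt\eta\ \Big|\ J\Big)\le e^{-c_\eta N}$$
*for all large $N$ and all $J\in\mathcal K_N$.*

*Proof.* Put $v_t(x)=\nabla H(x)-(\langle x,\nabla H(x)\rangle+\tau_t)x$. The Itô form of (1) is
$$dX_t=v_t(X_t)\,dt+\sqrt{2\tau_t}\,dB_t+dE_t,\qquad dE_t=\frac{\tau_t}NX_t\,dt-\sqrt{2\tau_t}\,X_t\langle X_t,dB_t\rangle.$$
In the norm $\|\cdot\|$, the martingale part of $E$ has quadratic variation $O(1/N)$. By the dimension-free exponential inequality for continuous martingales [KS91], $\sup_{t\le T}\|E_t\|\le\eta^2$ except with probability $e^{-c_\eta N}$.

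Take $x_0=X_0$ and $Z_k=(B_{(k+1)\eta}-B_{k\eta})/\sqrt\eta$. By Gaussian concentration, outside another event of exponentially small probability, the following hold throughout each step:
$$\|B_t-B_{k\eta}\|\le2\sqrt\eta,\qquad\Big\|\int_{k\eta}^t(\sqrt{\tau_s}-\sqrt{\tau_{k\eta}})\,dB_s\Big\|\le C\eta^{3/2},$$
$$|\|Z_k\|^2-1|+|\langle Z_k,x_k\rangle|+|\langle Z_k,\nabla H(x_k)\rangle|\le\eta^2.$$
Then $\|w_k\|^2=1+2\eta(\langle x_k,\nabla H(x_k)\rangle+\tau_{k\eta})+O(\eta^2)$. So both $z_k=x_k$ and $z_k=X_{k\eta}$ satisfy
$$z_{k+1}=z_k+\eta\,v_{k\eta}(z_k)+\sqrt{2\tau_{k\eta}\,\eta}\,Z_k+O(\eta^{3/2}).$$
By (3), $v_t$ is Lipschitz on $\mathbb S$, uniformly in $N$. The discrete Grönwall lemma completes the proof. ∎

*Proof of Theorem 2.* Apply Theorem 1(ii) at time $k\eta$, and Lemma 7 with horizon $T+1$. Since $|f(x)-f(x')|\le LN\|x-x'\|$ on $\mathbb S$, it suffices to take $\eta_0$ small enough for Lemma 7 and such that $LC_{T+1}\sqrt{\eta_0}\le\delta$. ∎

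*Proof of Theorem 3.* Let $g$ attain the minimum in (6) with $h=0$. Then
$$\lim_{N\to\infty}\frac{\max H}N-\mathsf{ALG}=\frac12\int_0^1\Big(\sqrt{g\xi''}-\frac1{\sqrt g}\Big)^2dq.$$
This is positive, because $g$ is concave and $(\xi'')^{-1/2}$ is not. Denote it by $4\delta$.

We use the following result of Huang and Sellke [HS23, Theorem 1 and Corollary 1.8]. For fixed $K,\varepsilon>0$ and large $N$, every $K$-Lipschitz map $\mathcal A$ from the disorder to $\{|x|^2\le N\}$, with Euclidean distances, satisfies
$$\mathbb P\big(H(\mathcal A(J))\ge N(\mathsf{ALG}+\varepsilon)\big)\le e^{-cN}.$$

Fix $\eta$ and $k$. With high probability, $\|w_j\|^2\ge\tau_{j\eta}\,\eta$ for all $j<k$. We may therefore replace the normalization in (2) by $w_j/\max\{\|w_j\|,\sqrt{\tau_{j\eta}\,\eta}\}$.

Condition on $x_0$ and the noise. The gradient $\nabla H(x)$ is linear in $J$, with $|\nabla H(x)|\le C|J|$ for $\|x\|\le1$. Together with (3), this shows that $x_k$ is a Lipschitz function of $J\in\mathcal K_N$, with a constant independent of $N$ and of the noise. Extend it to all $J$ by Kirszbraun's theorem, and project onto the ball. The cited result gives $H(x_k)\le N(\mathsf{ALG}+\delta)$ with high probability.

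By Lemma 7 with a small $\eta$ dividing $t$, we also have $H(X_t)\le N(\mathsf{ALG}+2\delta)$ with high probability. Both assertions follow. ∎

## 7. Conclusion

We have characterized the finite spherical mixtures without external field on which SA finds the global minimum, to any relative accuracy, in dimension-free time. They are exactly those on which some Lipschitz algorithm does so. On these landscapes, slow cooling keeps the law locally stationary, and local stationarity keeps it close to equilibrium.

Several problems remain. Theorem 4 is proved by compactness, so our cooling rate is not an explicit function of $\delta$. When Assumption 1 fails, we do not determine the energy that SA reaches, or whether it equals $\mathsf{ALG}$. It would also be interesting to treat the Sherrington–Kirkpatrick model. There the entropy of a TAP state is not a function of its norm alone, so Step 2 of Section 4 would need a new idea.
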